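\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{fact}[equation]{Fact}
\newtheorem{example}[equation]{Example}
\newtheorem{defi}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\OO}{\mathcal O}
\newcommand{\hhat}{\widehat h}
\DeclareMathOperator{\dist}{dist}

\begin{document}

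\title{Integral points for H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a H\'enon map over the function field of a curve in characteristic zero, and let $D$ be a plane curve of positive canonical height. We show that the periodic points of $f$ which are $S$-integral with respect to $D$ are not Zariski dense. This is the analogue of Ih's conjecture for such maps. It follows from a logarithmic equidistribution theorem for Galois orbits of periodic points, valid at every place and for every curve.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a finite set of places of a number field, including the archimedean ones. A point is $S$-integral with respect to a divisor if none of its conjugates meets the divisor modulo a prime outside $S$. Ih predicted that special points rarely have this property (see \cite{BIR}).

\begin{conjecture}\label{Ih}
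{\rm (a)} If an effective divisor on an abelian variety has a component which is not a torsion coset, then the torsion points which are $S$-integral with respect to it are not Zariski dense.

{\rm (b)} A rational function of degree at least $2$ has only finitely many preperiodic points which are $S$-integral with respect to a given non-preperiodic point.
\end{conjecture}

Baker, Ih and Rumely \cite{BIR} settled the cases of $\mathbb G_m$ and of elliptic curves, Ih and Tucker \cite{IT} that of Chebyshev polynomials, and Petsche \cite{Pet} that of a base point lying in the Fatou set at every place. In each case one has to pass to the limit in Galois averages of a function with a logarithmic singularity. Equidistribution alone does not allow this \cite{Aut}, although it does when the divisor has height zero \cite{CLT}. In higher dimension there are results of Dimitrov and Habegger \cite{DH} for tori and of de Jong, Laga and Shokrieh \cite{dJLaS} for abelian varieties. The work closest to ours is that of de Jong, Looper and Shokrieh \cite{dJLoS}, who prove a function field analogue of Conjecture~\ref{Ih}(a). These higher dimensional results rely on the group law.

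Here we prove the function field analogue for the basic two-dimensional systems with no group law. Let $k$ be an algebraically closed field of characteristic $0$, let $B$ be a smooth projective curve over $k$, and let $K=k(B)$. A \emph{H\'enon map} $f$ is the composition, for $j=1,\dots,r$ in this order, of automorphisms
$$(x,y)\longmapsto (y,\;p_j(y)-a_jx),\qquad a_j\ne0,\quad d_j:=\deg p_j\ge2 .$$
Over $\overline K$, every automorphism of $\bA^2$ of dynamical degree larger than $1$ is conjugate to such a map \cite{FM}. At each place $v$ of $K$, the map $f$ has an equilibrium measure $\mu_v$. The canonical height of the curve $D=\{P=0\}$ is the nonnegative number
$$\hhat_f(D)=\sum_v m_v(P),\qquad\text{where}\quad m_v(P)=\int\log|P|_v\,d\mu_v$$
(see Section~\ref{generalities}).

\begin{thm}\label{main}
Let $f$ be a H\'enon map over $K$, let $D\subset\bA^2$ be a curve over $K$ with $\hhat_f(D)>0$, and let $S$ be a finite set of places of $K$. Then the periodic points of $f$ in $\bA^2(\overline K)$ which are $S$-integral with respect to $D$ are not Zariski dense.
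\end{thm}

Positivity of the height replaces the hypothesis of Conjecture~\ref{Ih}(a). It cannot be omitted: if $f$ and $D$ are defined over $k$, then every periodic point outside $D$ is integral.

By Dujardin and Favre \cite[Theorem A]{DF}, a curve can contain infinitely many periodic points only if the Jacobian $a_1\cdots a_r$ is an algebraic number all of whose conjugates have modulus $1$. This gives a finiteness statement.

\begin{cor}\label{finite}
If, in addition, the Jacobian of $f$ is not such a number (for instance, if it is nonconstant), then only finitely many periodic points are $S$-integral with respect to $D$.
\end{cor}

We deduce Theorem~\ref{main} from the following limit formula. A sequence of points is \emph{generic} if each curve contains only finitely many of its terms.

\begin{thm}\label{limit}
Let $f$ be a H\'enon map over $K$, let $P\in K[x,y]$ be nonconstant, and let $\{z_i\}$ be a generic sequence of periodic points. Then for every place $v$ of $K$,
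$$\lim_{i\to\infty}\frac1{[K(z_i):K]}\sum_{\sigma}\log|P(z_i^\sigma)|_v=m_v(P),$$
where $z_i^\sigma$ runs over the conjugates of $z_i$ over $K$.
\end{thm}

There is no hypothesis on the reduction of $f$, on the size of the Galois orbits, or on the position of $D$ relative to the Julia set.

No theory of linear forms in logarithms is available in this setting, and we use complex dynamics instead. We view $z_i$ as a branched covering $X_i$ of $B(\C)$. If the limit formula fails, then a few sheets of $X_i$ are extremely close to $D$, and we run Brownian motion on $X_i$ starting from them. Orbits passing through a curve account for only half of the entropy of $f$, so these sheets are far from the typical ones in the averaged orbit metric. Using Pesin theory, we show that Brownian paths cannot jump across this gap. It follows that the error in the limit formula, as a function of the complex parameter, is superharmonic. It is therefore constant, and so it contributes nothing to the order of vanishing at $v$.

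The paper is organized as follows. Section~\ref{generalities} contains the definitions and the known facts which we need. Section~\ref{preliminary} is about complex H\'enon maps and involves no arithmetic. Theorems~\ref{main} and~\ref{limit} are proved in Section~\ref{proofs}.

\section{Generalities}\label{generalities}

\subsection{H\'enon maps}
Let $d=d_1\cdots d_r$, and let $c_j$ be the leading coefficient of $p_j$. Extend the indices periodically to $\Z$, and define polynomials $x_j$ by $x_0=x$, $x_1=y$ and
\begin{equation}\label{recurrence}
p_j(x_j)=x_{j+1}+a_jx_{j-1}\qquad(j\in\Z).
\end{equation}
Then $x_j\circ f=x_{j+r}$. The top homogeneous part of $x_j$ is a multiple of $y^{d_1\cdots d_{j-1}}$ for $j\ge1$, and of $x^{d_0d_{-1}\cdots d_{j+1}}$ for $j\le0$. Hence each monomial in $x,y$ is, up to a scalar, the top part of exactly one product
\begin{equation}\label{basis}
\prod_jx_j^{e_j},\qquad 0\le e_j<d_j .
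\end{equation}
In particular, the polynomials of degree at most $n$ have a basis of products \eqref{basis} with $\sum e_j=O(\log n)$.

The scheme of fixed points of $f^n$ is given by \eqref{recurrence} with $j\in\Z/rn\Z$. The leading monomials $x_j^{d_j}$ of these equations are pairwise coprime. So its coordinate ring $A_n$ has dimension $d^n$, with basis \eqref{basis}. Thus periodic points are algebraic over any field of definition of $f$.

\subsection{Places and $S$-integrality}
The places of $K$ are the points $v\in B(k)$. We put $|w|_v=e^{-\operatorname{ord}_v(w)}$ and fix an extension to $\overline K$. For a point or a polynomial, $\|\cdot\|$ is the largest absolute value of a coordinate or a coefficient. A point $z$ is \emph{$S$-integral} with respect to $D=\{P=0\}$ if
$$|P(z^\sigma)|_v=\|P\|_v\max\{1,\|z^\sigma\|_v\}^{\deg P}$$
for all $v\notin S$ and all conjugates $z^\sigma$. Equivalently, the closures of $z$ and $D$ in $\bP^2\times(B\setminus S)$ are disjoint.

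\subsection{Green functions and Mahler measures}
In this subsection the ground field is $\C$ or a completion $K_v$, and $C$ denotes constants depending only on $d_1,\dots,d_r$. Let $\Lambda$ be the maximum of $\log^+|w|$, where $w$ runs over the $a_j^{\pm1}$, the $c_j^{-1}$ and the coefficients of the $p_j$. Over $\C$ we add $1$ to $\Lambda$. For a suitable $R=e^{C\Lambda}$, equation \eqref{recurrence} shows that
\begin{equation}\label{escape}
|x_j|>R,\ \ |x_j|\ge|x_{j\mp1}|\quad\Longrightarrow\quad R^{-1}|x_j|^{d_j}\le|x_{j\pm1}|\le R|x_j|^{d_j}.
\end{equation}
Consequently, a point has bounded two-sided orbit if and only if $|x_j|\le R$ for all $j$.

The map $\Psi_n=(x_{-rn},x_{rn+1})$ extends to an endomorphism of $\bP^2$ of degree $d^n$. Put $G_n=d^{-n}\log^+\|\Psi_n\|$ and $M_n=\max\{R,\|\Psi_n\|\}$. By \eqref{escape} we have $|x_j|\le M_n$ for $-rn\le j\le rn+1$, and then $R^{-C}M_n^d\le M_{n+1}\le R^CM_n^d$. So $G_n$ converges to a function $G$, and
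\begin{equation}\label{green}
|G-G_n|\le C\Lambda d^{-n}.
\end{equation}
The function $G$ is the maximum of the forward and backward escape rates. It vanishes exactly on the bounded orbits, and it defines a semipositive metric on $\OO_{\bP^2}(1)$ (compare \cite{Lee}). The probability measure $\mu=(dd^cG)^2$ is the \emph{equilibrium measure}. It is supported on $\{G=0\}$.

Put $m(P)=\int\log|P|\,d\mu$, and let $P_n$ be the norm of $P$ under the finite map $\Psi_n:\bA^2\to\bA^2$. Write $m^0$ for the classical logarithmic Mahler measure over $\C$, and for $\log\|\cdot\|_v$ over $K_v$.

\begin{lemma}\label{mahler}
We have $|m(P)-d^{-2n}m^0(P_n)|\le C\Lambda d^{-n}\deg P$.
\end{lemma}

\begin{proof}
The measure $(dd^cG_n)^2$ is $d^{-2n}$ times the pullback by $\Psi_n$ of the Haar measure of the unit torus, respectively of the Gauss point. So it integrates $\log|P|$ to $d^{-2n}m^0(P_n)$. Integrating by parts on $\bP^2$ (see \cite[Th\'eor\`eme 4.1]{CLT}), we find that the difference in question is the integral of $(G-G_n)\,dd^c(G+G_n)$ over the divisor of the rational function $P$. Now apply \eqref{green}.
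\end{proof}

\subsection{Canonical height of a curve}
At almost all places of $K$ we have $\Lambda=0$. At such a place, $m_v(P)=\log\|P\|_v$ and the periodic points are $v$-integral. Writing $h(P)=\sum_v\log\|P\|_v$, we obtain from Lemma~\ref{mahler} that
$$\hhat_f(D)=\lim_{n\to\infty}d^{-2n}h(P_n)\ge0\qquad\text{and}\qquad\hhat_f(D)=h(P)+O_f(\deg P).$$

For the adelic metric defined by $G$, the periodic points have height $0$. So does $\bP^2$, since this holds for each $G_n$. By the Mahler formula of \cite{CLT}, $\hhat_f(D)$ is therefore the height of the closure of $D$. By Gubler's theorem \cite[Theorem 1.1]{Gub}, the Galois orbits of a generic sequence of periodic points equidistribute to $\mu_v$. Since $\log|P|_v$ is upper semicontinuous, we get the easy half of Theorem~\ref{limit}:
\begin{equation}\label{easy}
\limsup_{i\to\infty}\frac1{[K(z_i):K]}\sum_\sigma\log|P(z_i^\sigma)|_v\le m_v(P).
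\end{equation}

\begin{example}
Let $K=k(t)$ and $f(x,y)=(y,y^2+t-2x)$. At the place $\infty$, every bounded orbit satisfies $|x_j|=|t|^{1/2}$ for all $j$. At the other places $\Lambda=0$. Hence each line $x=c$ with $c\in K$ has height at least $1/2$, and Corollary~\ref{finite} applies to it.
\end{example}

\subsection{Complex H\'enon maps}
Over $\C$, let $\cK_f$ be the compact set of points with bounded two-sided orbit.

\begin{fact}[\cite{BS,BLS1,BLS2}]\label{BLS}
The measure $\mu$ is the pluripotential equilibrium measure of $\cK_f$. It is $f$-invariant and Bernoulli, with entropy $\log d$. The fixed points of $f^n$, counted with multiplicity, equidistribute to $\mu$.
\end{fact}

Let $\ell_n=\binom{n+2}2$. For an $\ell_n$-tuple of points, let $V_n$ be the determinant of the values at these points of a basis of the polynomials of degree at most $n$.

\begin{fact}[\cite{BBW}]\label{fekete}
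If $\ell_n$-tuples of points of $\cK_f$ satisfy $|V_n|\ge e^{-o(n\ell_n)}\sup_{\cK_f^{\ell_n}}|V_n|$ along a sequence $n\to\infty$, then they equidistribute to $\mu$.
\end{fact}

\section{Preliminary results on complex H\'enon maps}\label{preliminary}

We begin with two results about a single map over $\C$.

\begin{lemma}\label{moments}
There is no $z\in\C^2$ such that $\int\varphi\,d\mu=\varphi(z)$ for all $\varphi\in\C[x,y]$.
\end{lemma}

\begin{proof}
Such a point $z$ is fixed by $f$, because $\mu$ is invariant. Replacing $x_j$ by $x_j-x_j(z)$, we may assume that $p_j(0)=0$ for all $j$, and that every nonconstant monomial in the $x_j$ has integral $0$.

By Fact~\ref{BLS}, $\int\varphi\,d\mu$ is the limit of $d^{-n}$ times the trace of multiplication by $\varphi$ on $A_n$. Take $\varphi=\prod x_j^{n_j}$. To compute a diagonal entry in the basis \eqref{basis}, we multiply a basis element by $\varphi$ and repeatedly rewrite a factor $x_j^{d_j}$ by means of \eqref{recurrence}, following one term at each step. Call a step a \emph{transfer} from $j$ to $j\pm1$ if the term followed is $x_{j\pm1}$. Suppose that a sequence of steps returns to the original basis element, with $t_j$ transfers from $j$ and $s_j$ transfers to $j$. Then
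\begin{equation}\label{balance}
n_j+s_j\ge d_jt_j\quad\text{for all }j,\qquad\sum s_j=\sum t_j.
\end{equation}
The inequalities are equalities if every step is a transfer.

First let $\varphi=x_j^e$ with $1\le e<d_j$. If a transfer occurs, then the first one is from $j$. Summing \eqref{balance} gives $e\ge\sum_l(d_l-1)t_l$, so it is the only one. Then $s_j=0$ and $e\ge d_j$, which is false. Hence no transfer occurs, and $\int x_j^e\,d\mu$ is the mean of the $e$-th powers of the roots of $p_j$. These means vanish and $p_j(0)=0$, so $p_j(y)=c_jy^{d_j}$ for all $j$.

Now every step is a transfer. Let $\varphi=x_0^{d_0-1}x_1^{d_1-1}$. Then $s_j=d_j(t_j-1)+1$ and $t_j\ge1$ for $j=0,1$, while $s_j=d_jt_j$ for the other $j$. As $\sum s_j=\sum t_j$, there are exactly two steps, one from $0$ to $1$ and one from $1$ to $0$. So the diagonal entry at \eqref{basis} is $0$ if $e_0=e_1=0$, and is $a_1/(c_0c_1)$ otherwise. Thus
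$$\int\varphi\,d\mu=\Bigl(1-\frac1{d_0d_1}\Bigr)\frac{a_1}{c_0c_1}\ne0,$$
a contradiction.
\end{proof}

\begin{defi}
Let $0<\epsilon<1$. An \emph{$\epsilon$-barrier} is a continuous plurisubharmonic function $\psi$ from an open neighborhood of $\cK_f$ to $[-1,0]$, such that $\{\psi>-1\}$ has diameter at most $\epsilon$. A point $z\in\cK_f$ is \emph{$\epsilon$-pinned} if $\psi(z)>-\epsilon$ for some $\epsilon$-barrier $\psi$.
\end{defi}

\begin{lemma}\label{barrier}
If $\nu$ is an ergodic invariant probability measure on $\cK_f$ with positive entropy, then $\nu$-almost every point is $\epsilon$-pinned.
\end{lemma}

\begin{proof}
By Ruelle's inequality for $f$ and $f^{-1}$, the Lyapunov exponents of $\nu$ satisfy $\chi>0>\chi'$. Fix a small $\kappa>0$. We use affine Pesin charts $w=(w_1,w_2)$ centered at almost every point (see \cite[\S2]{BLS1}), rescaled so that $f^{\pm1}$ is $C^1$-close to a diagonal linear map on $\|w\|\le2$. By a \emph{vertical graph} we mean a set $\{w_1=\gamma(w_2),\ |w_2|\le1\}$, where $\gamma$ is holomorphic, $\frac12$-Lipschitz and bounded by $1$. The charts have the following standard properties, together with their analogues for $f^{-1}$.
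\begin{enumerate}
\item The local unstable manifold $W_z$ is a disc through the origin of the unit bidisc, and $f^{-1}$ maps $W_{f(z)}$ into $W_z$ with Lipschitz constant $e^{-\chi+\kappa}$.
\item The preimage of a vertical graph at $f(z)$ meets the unit bidisc at $z$ in a vertical graph, on which $f$ has Lipschitz constant $e^{\chi'+\kappa}$.
\item On $\|w\|\le2$, the map $f$ has Lipschitz constant $e^{\chi+\kappa}$.
\end{enumerate}

The disc $W_z$ is not contained in $\cK_f$, since otherwise Cauchy's estimate would contradict $\chi>0$. By Poincar\'e recurrence, for almost every $z$ there are $c>0$ and infinitely many $l>0$ such that $W_{f^l(z)}$ contains a point $q_l$ whose distance from $\cK_f$, in the chart, exceeds $c$.

Pull back $l$ times the vertical disc $\{w_1=\text{const}\}$ through $q_l$. By (2) we obtain a vertical graph $w_1=\gamma_l(w_2)$ at $z$, and $|\gamma_l(0)|\le2e^{-l(\chi-\kappa)}$ by (1). Suppose that $|w_2|\le1$ and $|w_1-\gamma_l(w_2)|\le e^{-l(\chi+2\kappa)}$. By (2) and (3), $f^l(w)$ is within $e^{-l\kappa}+2e^{l(\chi'+\kappa)}$ of $q_l$, so $w\notin\cK_f$ if $l$ is large. Therefore
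$$\psi_1(w)=-1-\frac{\log|w_1-\gamma_l(w_2)|}{l(\chi+2\kappa)}$$
is negative and pluriharmonic near each point of $\cK_f$ in the open unit bidisc. Moreover $\psi_1(0)\ge-3\kappa/\chi-o(1)$ as $l\to\infty$.

Choose $\rho<1$ so that $\{\|w\|\le\rho\}$ has diameter at most $\epsilon$ in the original coordinates. Since $|\gamma_l(w_2)|\le|w_2|/2+o(1)$, we have $\psi_1\le-1+o(1)$ wherever $|w_1|=\|w\|\ge\rho/2$. The same construction for $f^{-1}$ gives a function $\psi_2$, with the coordinates exchanged. For $\kappa$ small and $l$ large, $\psi_1+\psi_2$ exceeds $-\epsilon/2$ at the origin, and it is less than $-1/2$ on $\cK_f\cap\{\rho/2\le\|w\|\le\rho\}$. Put $\psi=\max\{2\psi_1+2\psi_2,-1\}$ on $\|w\|<\rho$, and $\psi=-1$ elsewhere. On a small enough neighborhood of $\cK_f$, this is the required barrier.
\end{proof}

For the rest of this section, $\Delta\subset\C$ is an open disc with area measure $dA$, and $f_b$ is a holomorphic family of H\'enon maps, with fixed degrees $d_j$, over a neighborhood of $\overline\Delta$. Write $\cK_b$ and $\mu_b$ for the objects attached to $f_b$, and put
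$$\cK=\{(b,z):b\in\overline\Delta,\ z\in\cK_b\},\qquad F(b,z)=(b,f_b(z)),\qquad\lambda=\int_\Delta\mu_b\,dA(b).$$
The set $\cK$ is compact by \eqref{escape}. On it we use the pseudometrics
$$\dist_n\bigl((b,z),(b',z')\bigr)=\frac1{2n+1}\sum_{|l|\le n}\bigl|f_b^l(z)-f_{b'}^l(z')\bigr|,$$
where $|\cdot|$ is the Euclidean norm.

Let $\cB(\epsilon,\rho)$ be the set of $(b,z)\in\cK$ such that $\psi(z)>-\epsilon$ for some $\epsilon$-barrier $\psi$ whose domain contains $\cK_{b'}$ for all $b'\in\overline\Delta$ with $|b'-b|\le\rho$. By compactness, this set is open in $\cK$, and as $\rho\to0$ it increases to the set of all $\epsilon$-pinned points. Define the open set
$$\cG_n(\epsilon,\rho)=\bigl\{y\in\cK:\ \#\{|l|\le n:F^l(y)\notin\cB(\epsilon,\rho)\}\le\epsilon(2n+1)\bigr\}.$$

\begin{prop}\label{test}
For each $\epsilon\in(0,1)$ there is $\theta\in(0,1)$ with the following property. For every $\gamma>0$ there exist $\rho>0$ and, for all large $n$, a function $\Phi_n$ which is the maximum of the moduli of finitely many functions holomorphic near $\overline\Delta\times\C^2$, such that
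$$\Phi_n\le1\ \text{ on }\cK,\qquad\Phi_n\ge\theta\ \text{ on }\cK\setminus\cG_n(\epsilon,\rho),\qquad\int\Phi_n\,d\lambda\le\gamma.$$
\end{prop}

It is essential that $\theta$ does not depend on $\gamma$.

\begin{proof}
The $\mu_b$-integral of a polynomial is holomorphic in $b$, being a locally bounded limit of normalized traces. By Lemma~\ref{moments} and compactness, there are $c>0$ and a finite set $\cA\ni0$ of holomorphic functions $\varphi(b,z)$ such that $\int\varphi(b,\cdot)\,d\mu_b=0$ for all $b$, and such that on $\cK$ we have $|\varphi|\le1$ and $\max_{\varphi\in\cA}\operatorname{Re}\varphi>c$. Put $\theta=c\epsilon/3$.

Let $\eta>0$. A \emph{dictionary} of length $L$ is a set of at most $e^{\eta L}$ words in $\cA^L$. Given $L_0$, let $\cE_n$ be the set of sequences $(\varphi_l)_{|l|\le n}$ which are segments of concatenations of words from a single dictionary of length at most $L_0$. Then $\log\#\cE_n\le\eta(2n+1)+O(1)$. Define
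$$\Phi_n=\max_{(\varphi_l)\in\cE_n}\Bigl|\frac1{2n+1}\sum_{|l|\le n}\varphi_l\circ F^l\Bigr|.$$
Clearly $\Phi_n\le1$ on $\cK$.

{\bf Step 1.} \emph{If $\eta$ is small enough, then $\limsup_n\int\Phi_n\,d\lambda<\gamma$ for every $L_0$.}

Fix $b$ and $\kappa>0$. Take a finite partition $\cP$ of $\cK_b$ such that each $\varphi\in\cA$ oscillates by at most $\kappa$ on each atom. Write $H$ for Shannon entropy. Since $\mu_b$ is Bernoulli, the tail of $\cP$ is trivial, so there is $N$ with $h_{\mu_b}(f_b^N,\cP)\ge H(\cP)-\kappa$.

Let $z$ have law $\mu_b$, and let $\xi_l$ be the atom containing $f_b^l(z)$. Choose $\mathbf e=(\omega,(\varphi_l))\in\{\pm1,\pm\sqrt{-1}\}\times\cE_n$, depending on $z$, such that
$$\Phi_n(b,z)\le\frac2{2n+1}\sum_l\operatorname{Re}\bigl(\omega\,\varphi_l(F^l(b,z))\bigr).$$
If $I$ is the intersection of $[-n,n]$ with a residue class modulo $N$, then
$$\sum_{l\in I}H(\xi_l\mid\mathbf e)\ge H\bigl((\xi_l)_{l\in I}\bigr)-H(\mathbf e)\ge\#I\cdot(H(\cP)-\kappa)-\log(4\#\cE_n).$$
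So the mutual information of $\xi_l$ and $\mathbf e$, averaged over $l$, is at most $\kappa+N\eta+o(1)$.

In the $l$-th term above, replace the value of $\varphi_l$ by its mean over the atom $\xi_l$. This costs at most $\kappa$, and the new term would have expectation $0$ if $\xi_l$ and $\mathbf e$ were independent. Pinsker's inequality now gives
$$\sup_{L_0}\,\limsup_{n\to\infty}\int\Phi_n\,d\mu_b\le2\kappa+2\sqrt{2(\kappa+N\eta)}.$$
Thus for each $b$ the left side tends to $0$ with $\eta$. Integrating over $b$, with Fatou's lemma and bounded convergence, finishes Step 1. We fix such an $\eta$.

{\bf Step 2.} \emph{For suitable $L_0$ and $\rho$, we have $\Phi_n\ge\theta$ outside $\cG_n(\epsilon,\rho)$ for all large $n$.}

Otherwise, for each integer $q$ there are $n_q\ge q$ and $y_q\notin\cG_{n_q}(\epsilon,1/q)$ such that $\Phi_{n_q}(y_q)<\theta$ when $L_0=q$. Passing to a subsequence, the uniform measures on $(F^l(y_q))_{|l|\le n_q}$ converge to an invariant measure $\nu$ carried by one fiber. Each closed set $\cK\setminus\cB(\epsilon,\rho)$ has $\nu$-measure at least $\epsilon$. Hence so does the set of points which are not $\epsilon$-pinned. By Lemma~\ref{barrier} and ergodic decomposition, $\nu\ge\epsilon\nu_0$ for an invariant probability measure $\nu_0$ of entropy zero.

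Choose a map $y\mapsto\varphi^y$ from $\cK$ to $\cA$, locally constant off a closed $\nu$-null set, such that $\operatorname{Re}\varphi^y(y)>c$. The \emph{name} of $y$ is the word $(\varphi^{F^l(y)})_{0\le l<L}$. Its Shannon entropy under $\nu_0$ is $o(L)$. So for some $L$ there is a dictionary of length $L$ which contains the zero word and the names of a set of $\nu_0$-measure at least $1/2$.

Let $q\ge L$ be large, and write $n=n_q$. There are at least $\epsilon(2n+1)/3$ blocks $[l,l+L-1]\subset[-n,n]$ such that the name of $F^l(y_q)$ is in the dictionary. A proportion at least $1/L$ of them start in the same residue class modulo $L$. Use these names on these blocks, and $0$ elsewhere. The resulting element of $\cE_n$ shows that $\Phi_n(y_q)\ge c\epsilon/3=\theta$, a contradiction.
\end{proof}

The last lemma of this section separates curves from typical points.

\begin{lemma}\label{gap}
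There is $\epsilon_0>0$ such that, for all $b,b'\in\overline\Delta$ and every algebraic curve $\Gamma\subset\C^2$,
$$\lim_{n\to\infty}\mu_b\bigl\{z:\ \dist_n((b,z),(b',z'))\le\epsilon_0\text{ for some }z'\in\Gamma\cap\cK_{b'}\bigr\}=0.$$
\end{lemma}

\begin{proof}
The map $F|_{\cK}$ extends to a $C^\infty$ self-map of a sphere, so it is asymptotically entropy-expansive \cite{Buz}. By \cite{Bow,Mis}, there is $\vartheta\in(0,1)$, independent of $b$, such that $h_{\mu_b}(f_b,\cP)\ge\frac78\log d$ whenever $\cP$ is the partition given by a grid of cubes of side $\vartheta$ in $\C^2$. Let $\kappa>0$ be small, and put $\epsilon_0=\kappa^2\vartheta/2$. By averaging over translations, we can choose the grid so that the $\kappa\vartheta$-neighborhood of the faces has $\mu_b$-measure at most $8\kappa$.

Following Gromov \cite{Gro}, embed $\Gamma$ in $\C^{2(2n+1)}$ by $(f_{b'}^l)_{|l|\le n}$. Each coordinate has degree $O(d^n)$ on $\Gamma$, so the image has area $O(nd^n)$ in a polydisc of fixed radius. Lelong's lower bound for the area in a ball then gives a set $Z\subset\Gamma\cap\cK_{b'}$ of $O(nd^n)$ points such that the orbit of any point of $\Gamma\cap\cK_{b'}$ stays within $\kappa\vartheta/2$ of the orbit of some point of $Z$, for $|l|\le n$.

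Let $z$ belong to the set in the statement. Its orbit is within $\kappa\vartheta$ of the orbit of some point of $Z$, except for a proportion $\kappa$ of the indices. By the ergodic theorem, after discarding a set of measure $o(1)$, its orbit is within $\kappa\vartheta$ of a face for a proportion at most $9\kappa$ of the indices. So the sequence of cubes visited by $z$ differs from that of a point of $Z$ in at most $10\kappa(2n+1)$ places.

The number of cubes involved is bounded independently of $b$, $b'$ and $\kappa$. Hence, if $\kappa$ is small in terms of this bound and $n$ is large, at most $d^{\frac34(2n+1)}$ sequences arise. Since $\frac34<\frac78$, their total measure tends to $0$ by the Shannon--McMillan--Breiman theorem.
\end{proof}

\section{Ih's Conjecture for H\'enon maps}\label{proofs}

As in \cite{BIR}, the integrality statement follows from the limit formula and the product formula.

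\begin{proof}[Proof of Theorem~\ref{main}]
Enlarge $S$ so that $\Lambda=0$ and $\|P\|_v=1$ for $v\notin S$. Suppose that the $S$-integral periodic points are Zariski dense. They are defined over a countable algebraically closed field, and so is every irreducible curve containing infinitely many of them. We can therefore extract a generic sequence $\{z_i\}$ from them. For $v\notin S$ we have $|P(z_i^\sigma)|_v=1$ and $m_v(P)=0$. The product formula gives $\sum_{v\in S}\sum_\sigma\log|P(z_i^\sigma)|_v=0$ for all $i$. By Theorem~\ref{limit}, $\hhat_f(D)=\sum_{v\in S}m_v(P)=0$, contrary to the hypothesis.
\end{proof}

It remains to prove Theorem~\ref{limit}. Let $\alpha_i$ be the average in its statement. In view of \eqref{easy}, we need only reach a contradiction from the assumption that, along a subsequence,
\begin{equation}\label{false}
\sup_i\alpha_i<m_v(P).
\end{equation}
We pass to further subsequences freely, and we assume that $P(z_i)\neq0$.

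Let $k_0\subset k$ be a finitely generated field over which $B$, $v$, $f$ and $P$ are defined. Put $K_0=k_0(B)$ and $N_i=[K_0(z_i):K_0]$, and let $\mathcal N_i\in K_0^\times$ be the norm of $P(z_i)$ from $K_0(z_i)$. The Galois orbit of $z_i$ over $K_0$ splits into orbits over $K$. These are permuted transitively by $\operatorname{Gal}(\overline{k_0}/k_0)$, which fixes $v$. Hence
\begin{equation}\label{order}
\alpha_i=-\operatorname{ord}_v(\mathcal N_i)/N_i .
\end{equation}

Given an embedding $k_0\to\C$, let $B^\circ$ be the complement in $B(\C)$ of $v$ and of the zeros and poles of the $a_j$ and of the nonzero coefficients of $P$ and the $p_j$. Over $B^\circ$ we have holomorphic families $f_b$ and $P_b$. The field $K_0(z_i)$ defines a branched covering $\pi_i:X_i\to B^\circ$ of degree $N_i$, possibly disconnected. The point $z_i$ becomes a holomorphic map $X_i\to\C^2$ which sends $\pi_i^{-1}(b)$ into $\cK_b$. The functions $u_i=N_i^{-1}\log|\mathcal N_i|$ are subharmonic on $B^\circ$ and locally uniformly bounded above.

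The next proposition combines the transfinite diameter approach to equidistribution with heights over finitely generated fields, as in \cite{Mor}. Bases built from iterates are used in a similar way by Looper \cite{Loo}.

\begin{prop}\label{embedding}
There are an embedding $k_0\to\C$ and a subsequence such that $u_i$ converges in $L^1_{\rm loc}(B^\circ)$ to a function $u$, and such that $z_i(\pi_i^{-1}(b))$ equidistributes to $\mu_b$ for almost every $b\in B^\circ$.
\end{prop}

\begin{proof}
Choose a transcendence basis $s=(s_1,\dots,s_e)$ of $K_0/\Q$ whose first $e-1$ members lie in $k_0$. Let $\OO$ be the integral closure of $\Z[s]$ in $\overline{K_0}$. For a suitable nonzero $q\in\Z[s]$, the equations \eqref{recurrence} in the variables $qx_j$ become monic with coefficients in $\OO$. Thus for every periodic point $z$ we have $qx_j(z)\in\OO$. Considering the largest of these numbers along the cycle shows that they are at most $C(1+\|s\|)^C$ under every complex embedding, with $C$ independent of $z$.

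We claim that, for fixed $n$ and large $i$, no curve of degree at most $n$ contains all the $K_0$-conjugates of $z_i$. Consider the matrix of values at these conjugates of the monomials of degree at most $n$. Each entry of its reduced echelon form lies in $K_0$ and is a quotient of minors. So it equals $w_1/w_0$, where $w_0,w_1\in\OO$ obey a bound of the above form, with $C$ depending on $n$.

Let $M\in\Z[s][X]$ be the primitive minimal polynomial of $w_1/w_0$. The norm of $w_0X-w_1$ down to $\Q(s)[X]$ is a power of $M$ times a nonzero element of $\Z[s]$. Hence, for $\rho\ge1$, the mean of $\log|M|$ on the torus $|s_j|=\rho$, $|X|=1$ is at most $O_n(1+\log\rho)$. Letting $\rho\to\infty$ bounds the degree of $M$, and then $\rho=1$ bounds its coefficients. So only finitely many kernels occur as $i$ varies, and the claim follows because $\{z_i\}$ is generic.

By a \emph{random embedding} of a finite extension of $\Q(s)$ we mean the following: choose $s_1,\dots,s_e\in\C$ independently according to the Fubini--Study probability measure, and then choose one of the extensions uniformly. We have $\E\log|s_j-a|\ge0$ for all $a\in\C$. It follows that $\E\log|w|\ge0$ for nonzero $w\in\Z[s]$ and hence, taking norms, for nonzero $w\in\OO$. Also $\E\log^+|w|<\infty$ for every $w\in K_0$, so $\E\log R<\infty$.

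Form $V_n$ with the basis \eqref{basis}. For large $i$, choose a tuple of conjugates of $z_i$ at which $V_n\ne0$. For a random embedding of the Galois closure of $K_0(z_i)/K_0$ we have
$$\E\log|V_n|\ge-C\ell_n\log n\qquad\text{and}\qquad\log|V_n|\le C\ell_n\log n\cdot(1+\log R),$$
with $C$ independent of $n$ and $i$. The second bound holds for all tuples of points with bounded orbit. By Markov's inequality, the event $\log|V_n|<-\ell_n\sqrt n$ has probability $O(n^{-1/2}\log n)$.

Pass to a subsequence for which we may take $n=i^4$, so that these probabilities are summable. Then, for almost every embedding of $K_0$, the proportion of its extensions for which the event occurs tends to $0$. The tuples given by the other extensions equidistribute, by Fact~\ref{fekete}. Averaging over all extensions, we conclude that the conjugates of $z_i$ equidistribute.

A random embedding of $K_0$ consists of a random embedding of $k_0$ and a random point $b\in B(\C)$, whose law is equivalent to area. We have $\E u_i\ge-C$ and $u_i\le U:=C(1+\log R+\log^+\|P\|)$, and $U$ is integrable. By Fatou's lemma, for almost every embedding of $k_0$, the integral of $U-u_i$ over $b$ is bounded along a subsequence. Fix such an embedding for which equidistribution also holds at almost every $b$. The compactness theorem for subharmonic functions finishes the proof.
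\end{proof}

Write $m(b)=\int\log|P_b|\,d\mu_b$. By Lemma~\ref{mahler}, this function is locally bounded on $B^\circ$. The main step is the following.

\begin{prop}\label{constant}
The function $\delta=m-u$ is almost everywhere equal to a constant.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{limit}, given Proposition~\ref{constant}]
Let $\xi$ be a local coordinate at $v$. The polynomial $P_n$ specializes to the corresponding norm for $f_b$, and the quantity $\Lambda$ for $f_b$ is $O(\log|\xi(b)|^{-1})$. Over $\C$, $m^0$ differs from $\log\|\cdot\|$ by an amount bounded in terms of the degree. Applying Lemma~\ref{mahler} both at $b$ and at $v$, we obtain
$$m(b)=\bigl(m_v(P)+O(d^{-n})\bigr)\log|\xi(b)|^{-1}+O_n(1).$$
Thus $m(b)/\log|\xi(b)|^{-1}\to m_v(P)$ as $b\to v$.

Let a bar denote the mean over the circle $|\xi|=\rho$. For small $\rho<\rho_0$, Jensen's formula and \eqref{order} give $\alpha_i\log(\rho_0/\rho)\ge\overline{u_i}(\rho)-\overline{u_i}(\rho_0)$. Letting $i\to\infty$ and using Proposition~\ref{constant}, we get
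$$\sup_i\alpha_i\ge\frac{\overline m(\rho)-\overline m(\rho_0)}{\log(\rho_0/\rho)}$$
for almost all $\rho<\rho_0$. The right side tends to $m_v(P)$ as $\rho\to0$, which contradicts \eqref{false}.
\end{proof}

We now prepare the proof of Proposition~\ref{constant}. Fix a relatively compact coordinate disc $\Delta$ in $B^\circ$, and use the notation of Section~\ref{preliminary}. Replace $X_i$ by $\pi_i^{-1}(\Delta)$, and put $\lambda_i=N_i^{-1}\pi_i^*dA$. We pull back functions and subsets from $\cK$ to $X_i$ by $(\pi_i,z_i)$ without changing notation. By Proposition~\ref{embedding}, the images of the $\lambda_i$ in $\cK$ converge weakly to $\lambda$.

Let $g=c-\log|P|$, with the constant $c$ chosen so that $g\ge0$ on $\cK$. Then $g\in L^1(\lambda)$, and $g$ is superharmonic on each $X_i$. Choose $L_i\to\infty$ so slowly that
$$\int\min\{g,L_i\}\,d\lambda_i\to\int g\,d\lambda\qquad\text{and}\qquad L_i\,\lambda_i\{g>L_i\}\to0.$$
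On $X_i$ write $g=g_i^-+g_i^+$, where $g_i^-=g\,\mathbf 1_{\{g\le L_i\}}$. Our choice of $L_i$ ensures that the $g_i^-$ are uniformly integrable with respect to the $\lambda_i$, and that
\begin{equation}\label{defect}
g_i^-\lambda_i\to g\lambda\ \text{ on }\cK,\qquad(\pi_i)_*(g_i^+\lambda_i)\to\delta\,dA\ \text{ on }\overline\Delta,
\end{equation}
in the weak sense. In particular $\delta\ge0$.

Let $b_\tau$ be planar Brownian motion, killed at the time $\zeta$ when it leaves $\Delta$. Almost surely it avoids the branch values of $\pi_i$, so it lifts to a process $Y_\tau$ on $X_i$. The semigroup $\Pi_\tau$ of this process is sub-Markov, and time reversal shows that it is symmetric with respect to $\lambda_i$. A nonnegative superharmonic function of $Y_\tau$, set equal to $0$ once $Y_\tau$ leaves its domain, is a supermartingale.

Let $Q_i$ be the measure on paths with initial distribution $g_i^+\lambda_i$. Its total mass is at most a constant $C_0\ge1$. The distribution of $Y_\tau$ under $Q_i$ has density
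\begin{equation}\label{density}
\Pi_\tau g_i^+\le g-\Pi_\tau g_i^-\le g.
\end{equation}
Fix $T,M>0$, and consider the event
$$\Omega_i=\{T<\zeta,\ g(Y_T)\le M\}.$$
Our aim is to show that $Q_i(\Omega_i)\to0$.

\begin{lemma}\label{stay}
For all $\epsilon,\kappa\in(0,1)$ there is $\rho>0$ such that, for all large $n$,
$$\limsup_{i\to\infty}Q_i\bigl(\Omega_i,\ Y_\tau\notin\cG_n(\epsilon,\rho)\text{ for some }\tau\le T\bigr)\le\kappa.$$
\end{lemma}

\begin{proof}
Take $\theta$ from Proposition~\ref{test}, and choose $\beta\in(0,1)$ with $C_0\log\theta/\log\beta\le\kappa/2$. Apply that proposition with $\gamma=\kappa\beta/(2M)$.

At the first time the path is outside $\cG_n(\epsilon,\rho)$, we have $\Phi_n\ge\theta$. The function $-\log\Phi_n$ is nonnegative and superharmonic on the component of $X_i$ containing the path. So the conditional probability that $T<\zeta$ and $\Phi_n(Y_T)\le\beta$ is at most $\log\theta/\log\beta$. Such paths have mass at most $\kappa/2$.

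By \eqref{density}, the paths in $\Omega_i$ with $\Phi_n(Y_T)>\beta$ have mass at most $(M/\beta)\int\Phi_n\,d\lambda_i$. The limit of this quantity is at most $\kappa/2$.
\end{proof}

Next we show that the paths in $\Omega_i$ are continuous for $\dist_n$, uniformly in $n$. We use two time scales, as in Aldous's tightness criterion \cite{Ald}.

\begin{lemma}\label{nojump}
For all $\alpha,\kappa\in(0,1)$ there is $t>0$ such that, for all large $n$,
$$\limsup_{i\to\infty}Q_i\bigl(\Omega_i,\ \dist_n(Y_\tau,Y_{\tau'})>3\alpha\text{ for some }\tau,\tau'\le T,\ |\tau-\tau'|\le t\bigr)\le\kappa.$$
\end{lemma}

\begin{proof}
Put $\tau_0=0$. Let $\tau_{q+1}$ be the first time after $\tau_q$ at which $\dist_n(Y_\tau,Y_{\tau_q})=\alpha$, or $\infty$ if there is no such time before $\zeta$. Let $C_1\ge1$ bound the diameter of the projection of $\cK$ to $\C^2$.

Start the process at a point of $\cG_n(\epsilon,\rho)$, and run it while $b_\tau\in\Delta$ and $|b_\tau-b_0|<\rho$. Suppose that $F^l(Y_0)\in\cB(\epsilon,\rho)$, with barrier $\psi$. Then $-\psi(F^l(Y_\tau))$ is a nonnegative supermartingale starting below $\epsilon$. With probability at least $1-\epsilon$ it never reaches $1$, and in that case the $\C^2$-coordinate of $F^l(Y_\tau)$ moves by at most $\epsilon$. Averaging over $l$ gives $\E\sup_\tau\dist_n(Y_\tau,Y_0)\le3C_1\epsilon$. So the probability that $\tau_1\le t$ is at most $3C_1\epsilon/\alpha$ plus the probability that planar Brownian motion travels a distance $\rho$ by time $t$.

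Together with Lemma~\ref{stay}, this gives for each $p\in(0,1)$ a number $t(p)>0$ and, for all large $n$, a set $\cG^p\subset\cK$ such that:
\begin{enumerate}
\item from any starting point in $\cG^p$, the probability that $\tau_1\le t(p)$ is at most $p$;
\item the paths in $\Omega_i$ which do not stay in $\cG^p$ during $[0,T]$ have mass at most $\kappa/4+o(1)$ as $i\to\infty$.
\end{enumerate}

First take $p=1/2$. Estimate the expectation of $e^{-\tau_J}$ by the strong Markov property. We find that the paths with $\tau_J\le T$, and with $Y_{\tau_q}\in\cG^{1/2}$ for all $q<J$, have mass at most
$$C_0\,e^T\Bigl(\frac{1+e^{-t(1/2)}}2\Bigr)^J.$$
Fix $J$, independent of $n$, for which this is at most $\kappa/4$.

Now take $p=\kappa/(4C_0J)$ and $t=t(p)$. The paths with $Y_{\tau_q}\in\cG^p$ and $\tau_{q+1}-\tau_q\le t$ for some $q<J$ have mass at most $\kappa/4$.

For a path in $\Omega_i$ outside these four exceptional sets, a subinterval of $[0,T]$ of length $t$ contains at most one $\tau_q$. The triangle inequality finishes the proof.
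\end{proof}

\begin{lemma}\label{trapped}
We have $Q_i(\Omega_i)\to0$.
\end{lemma}

\begin{proof}
Let $\kappa\in(0,1)$, and put $\alpha=\epsilon_0/6$, with $\epsilon_0<1$ as in Lemma~\ref{gap}. By \eqref{density} and symmetry, for every $t>0$,
$$Q_i\bigl(t<\zeta,\ g(Y_t)\le L_i\bigr)\le\int g_i^-(1-\Pi_t1)\,d\lambda_i+\int_{\{g>L_i\}}\Pi_tg_i^-\,d\lambda_i.$$
The last term tends to $0$, because the $\Pi_tg_i^-$ are uniformly integrable. The first term on the right tends to $\int g(1-\Pi_t1)\,d\lambda$, which tends to $0$ with $t$. Choose an integer $J\ge2$ so large that, for $t=T/J$, this integral is at most $\kappa$ and the conclusion of Lemma~\ref{nojump} holds.

For $i$ large and a path in $\Omega_i$, let $q\le J$ be the least positive integer with $g(Y_{qt})\le L_i$. Let $n$ be large. After discarding paths of mass at most $2\kappa+o(1)$, we may assume that $q\ge2$, and that consecutive points among $Y_{(q-2)t}$, $Y_{(q-1)t}$, $Y_{qt}$ are within $3\alpha$ for $\dist_n$.

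For $y\in\cK$ and $L\le\infty$, let $W_L(y,\epsilon)$ be the set of $b\in\overline\Delta$ over which there is a point $y'\in\cK$ with $g(y')\ge L$ and $\dist_n(y,y')\le\epsilon$. Let $w_{n,L}(y)$ be the area of $W_L(y,\epsilon_0)$. By compactness, $w_{n,L}$ is upper semicontinuous and decreases to $w_{n,\infty}$ as $L\to\infty$. By Lemma~\ref{gap}, Fubini's theorem and bounded convergence, $\int w_{n,\infty}\,d\lambda\to0$ as $n\to\infty$. Therefore
\begin{equation}\label{thin}
\lim_{n\to\infty}\,\lim_{L\to\infty}\,\limsup_{i\to\infty}\int w_{n,L}\,d\lambda_i=0.
\end{equation}

Let $L$ be finite, and take $i$ so large that $L_i\ge L$. Since $g(Y_{(q-1)t})>L_i$, we have
$$b_{(q-1)t}\in W_L(Y_{(q-2)t},3\alpha)\subset W_L(Y_{qt},\epsilon_0).$$
Put $a=\kappa t/(C_0J)$. Given the path up to time $(q-2)t$, the point $b_{(q-1)t}$ has density at most $1/t$. So, for each fixed $q$, the paths for which the middle set has area at most $a$ and contains $b_{(q-1)t}$ have mass at most $\kappa/J$.

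All the remaining paths satisfy $w_{n,L}(Y_{qt})>a$ and $g(Y_{qt})\le L_i$. By \eqref{density}, their total mass is at most $J\int_{\{w_{n,L}>a\}}g_i^-\,d\lambda_i$. The numbers $J$ and $a$ do not depend on $n$ or $L$. By \eqref{thin} and uniform integrability, we can choose $n$ and then $L$ so that this mass is at most $\kappa$ for large $i$. Hence $\limsup_iQ_i(\Omega_i)\le4\kappa$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{constant}]
By \eqref{density},
$$Q_i\bigl(T<\zeta,\ g(Y_T)\le L_i\bigr)\le Q_i(\Omega_i)+\int_{\{g>M\}}g_i^-\,d\lambda_i.$$
Since $M$ is arbitrary, Lemma~\ref{trapped} and uniform integrability show that the left side tends to $0$. On the set $\{g>L_i\}$, the density of $Y_T$ is at most $g_i^+$. So, for every smooth function $\chi\ge0$ with compact support in $\Delta$,
$$\int g_i^+\,\Pi_T\chi\,d\lambda_i\le\int g_i^+\chi\,d\lambda_i+o(1).$$
By \eqref{defect}, this gives $\int\delta\,(\Pi_T\chi-\chi)\,dA\le0$. Dividing by $T$ and letting $T\to0$, we see that the distributional Laplacian of $\delta$ is nonpositive on $\Delta$.

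As $\Delta$ was arbitrary, $\delta$ agrees almost everywhere with a nonnegative superharmonic function on $B^\circ$. Such a function extends superharmonically across the punctures to the compact surface $B(\C)$, and so it is constant.
\end{proof}

This completes the proofs of Theorems~\ref{limit} and~\ref{main}.

\begin{remark}
We have not shown that the constant in Proposition~\ref{constant} is zero. For a constant family defined over a number field, that assertion is logarithmic equidistribution at an archimedean place, about which our argument says nothing. The argument also requires complex parameters, so it does not apply in positive characteristic.
\end{remark}

\end{document}
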